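\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,top=3.5cm,bottom=3.5cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\title{Removable Singularities in the Initial Data of the Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{GT}, Giesen and Topping proved that every Riemannian surface can be evolved by a Ricci flow that is complete at all positive times; a puncture, for instance, instantly becomes a cusp. We show that in every dimension $n\ge3$ a puncture is removable. A complete Ricci flow, defined for $t>0$, that attains a metric of bounded geometry away from a point, or away from a compact submanifold of codimension greater than $\sqrt{2n}$, must be the Hamilton--Shi flow. Nothing is assumed about its curvature or about the topology of the manifold carrying it. We also show that every complete flow out of isolated conical singularities inherits the initial lower bounds for scalar curvature and entropy. The main tool is a modified scalar curvature which controls the gradient of a solution of the heat equation.
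\end{abstract}

\maketitle

\section{Introduction}
The Ricci flow
\begin{equation}\label{rf}
\frac{\partial g(t)}{\partial t}=-2\Ric_{g(t)}
\end{equation}
was introduced by Hamilton in \cite{Ham}. By his work and that of Shi \cite{Shi} and Chen and Zhu \cite{CZ}, a complete metric of bounded curvature has a unique maximal evolution with bounded curvature on compact time intervals, the \emph{Hamilton--Shi flow}. In many situations, such as restarting the flow after a singularity, the initial metric is smooth only on an incomplete manifold. One then has to understand what a solution can do at the missing points.

On surfaces the answer is known. Giesen and Topping \cite{GT} and Topping \cite{Top2} showed that any smooth metric on a surface starts exactly one \emph{instantaneously complete} flow, that is, one which is complete for all $t>0$. The basic example is the punctured flat plane, whose puncture opens into a cusp asymptotic to curvature $-\frac1{2t}$, see \cite[Example 3.4]{Top3}. The punctured plane thus has two different complete evolutions: this one, and the static plane obtained by filling in the point. To compare such solutions we use the following notion from \cite{Top1}, here with incomplete initial metrics allowed.

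\begin{definition}\label{definitial}
Let $(M,g(t))$, $t\in(0,T]$, be a smooth Ricci flow with complete time-slices. It has $(\Omega,g_0)$ as \emph{initial condition} if $\Omega$ is embedded as an open subset of $M$ and $g(t)\to g_0$ in $C^\infty_{loc}(\Omega)$ as $t\searrow0$.
\end{definition}

The set $M\setminus\Omega$ is arbitrary, and the instantaneously complete flows are those with $M=\Omega$.

In \cite[Section 4]{Top3}, Topping raised the question of how much of the theory on surfaces extends to higher dimensions. We are not aware of a published answer even for the basic example: can the Ricci flow make $\R^n\setminus\{0\}$ complete, or grow new topology out of the origin, when $n\ge3$? The known uniqueness theorems do not apply. Chen's strong uniqueness theorem \cite{Chen} and its recent extension to all dimensions by Huang and Peng \cite{HP1,HP2} need no curvature bound, but they concern flows that are smooth and complete at $t=0$. Results for weakly attained initial data, such as \cite{DSS,FLS}, impose curvature conditions on the flow.

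We answer this question in all dimensions. A metric has \emph{bounded geometry} if it is complete, has positive injectivity radius, and each covariant derivative of its curvature is bounded.

\begin{theorem}\label{main}
Let $(N^n,g_0)$, $n\ge3$, have bounded geometry, and let $\Sigma\subset N$ be a compact submanifold without boundary, each of whose components has codimension greater than $\sqrt{2n}$. Suppose that a complete Ricci flow $(M,g(t))$, $t\in(0,T]$, has $(N\setminus\Sigma,g_0)$ as initial condition. Then the embedding $N\setminus\Sigma\to M$ extends to a diffeomorphism $N\to M$, under which $g(t)$ equals the Hamilton--Shi flow of $g_0$ as long as both are defined.
\end{theorem}

The hypothesis holds for finite sets in every dimension $n\ge3$, for curves if $n\ge4$, and for surfaces if $n\ge6$.

\begin{corollary}\label{cor}
If $\Sigma\ne\emptyset$ is as above, no instantaneously complete Ricci flow starts from $(N\setminus\Sigma,g_0)$. For $n\ge3$, the only complete Ricci flow with initial condition $\R^n\setminus\{0\}$ is static Euclidean space.
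\end{corollary}

The punctured plane times a flat torus shows that codimension two cannot be allowed in any dimension. So the condition on $\Sigma$ is optimal for $n=3,4$, and the result for points is optimal as regards $n$. For $n\ge5$ we do not decide the codimensions $3\le k\le\sqrt{2n}$. For the Yamabe flow on a closed manifold, Schulz \cite{Sch} proved that an instantaneously complete solution exists on $N\setminus\Sigma$ exactly when $\dim\Sigma>\frac{n-2}2$. Theorem \ref{main} covers all $\Sigma$ with $\dim\Sigma\le\frac{n-2}2$ and also larger ones. For example, the complement of a $3$-manifold in a $7$-manifold can be completed by the Yamabe flow but not by the Ricci flow.

The main difficulty is to bound the scalar curvature $R$ from below. A priori one only has Chen's estimate $R\ge-\frac n{2t}$, which the cusp attains asymptotically. Our solution of this problem also applies to initial metrics that are singular.

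\begin{definition}\label{defadm}
A Riemannian manifold $(\Omega^n,g_0)$ is \emph{$k$-admissible} if there are a smooth function $\rho\colon\Omega\to(0,1]$ and constants $\Lambda\ge1$ and $\Lambda_j,\rho_0>0$ such that:
\begin{itemize}
\item for each $x\in\Omega$, the ball $B(x,\rho(x)/\Lambda)$ is relatively compact in $\Omega$ and is a normal coordinate ball;
\item $|\nabla^j\Rm|\le\Lambda_j\rho^{-2-j}$ and $|\nabla^j\rho|\le\Lambda_j\rho^{1-j}$ for all $j\ge0$;
\item $|\nabla\rho|\le1$ on $\Omega$, and $\Delta\rho^2\ge2k$ on $\{\rho<\rho_0\}$.
\end{itemize}
\end{definition}

In Theorem \ref{main}, $N\setminus\Sigma$ is $k$-admissible for every $k$ smaller than the least codimension of $\Sigma$. One takes for $\rho$ a smooth truncation of the distance to $\Sigma$. Suppose instead that a space has bounded geometry away from finitely many conical singularities, near which $g_0=dr^2+r^2g_L+E$, with $(L,g_L)$ closed and $r^j|\nabla^jE|\to0$ for all $j$ as $r\to0$. Its regular part is $k$-admissible for every $k<n$, with $\rho$ a truncation of $(1-\e)r$.

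\begin{theorem}\label{scalar}
Let $(\Omega^n,g_0)$ be $k_0$-admissible for some $k_0>\sqrt{2n}$, with scalar curvature bounded from below. Then every complete Ricci flow $(M,g(t))$, $t\in(0,T]$, with initial condition $(\Omega,g_0)$ satisfies
\begin{equation*}
R_{g(t)}\ge\inf_\Omega R_{g_0}\qquad\text{and}\qquad\mu(M,g(t),\tau)\ge\mu(\Omega,g_0,t+\tau)\quad\text{for all }\tau>0,
\end{equation*}
where $\mu$ is Perelman's entropy.
\end{theorem}

In particular, for $n\ge3$ every complete flow out of a cone with $R\ge0$ has $R\ge0$. For gradient expanding solitons this is due to Chan \cite{Chan}, see also Bamler and Chen \cite{BC}. It is also known for the particular non-self-similar flows constructed by Deruelle, Ozuch and Schulze \cite{DOS} out of cones with $R>0$. Burkhardt-Guim \cite{BG} proved a related statement for the Ricci--DeTurck flow of almost Euclidean $L^\infty$ metrics.

Both theorems are deduced from the existence of a supersolution of the heat equation that blows up faster than $1/t$ at the singular set. We write $\square=\partial_t-\Delta$ and extend $\rho$ by zero to $M$.

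\begin{theorem}\label{super}
Under the assumptions of Theorem \ref{scalar}, there are $p\in(1,2)$, $t_0,c>0$ and a smooth function $H$ on $M\times(0,t_0]$ with
\begin{equation*}
\square H\ge0,\qquad c\,(t+\rho^2)^{-p}\le H\le c^{-1}t^{-p}.
\end{equation*}
\end{theorem}

We construct $H$ as a function of $t$ and of a solution $u$ of the heat equation starting from a multiple of $\rho^2$. This requires a gradient estimate for $u$, which in turn requires the lower bound for $R$ that we are trying to prove. We obtain the two estimates together by introducing a function $G\le R$ that controls $|\nabla u|$ and still satisfies $\square G\ge\frac2nG^2$. The quadratic term in this inequality compensates for the loss in the gradient estimate when $k^2>2n$.

Section \ref{prelim} collects the facts on complete flows that we need. The function $G$ is defined in Section \ref{modified}, and Theorem \ref{super} is proved in Section \ref{barrier}. Section \ref{sent} contains the proof of Theorem \ref{scalar} and Section \ref{smain} that of Theorem \ref{main}.

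Manifolds are connected and have no boundary, except that $\Sigma$ may be disconnected. Norms and derivatives refer to $g(t)$ unless another metric is indicated. The letters $C$ and $c$ denote positive constants whose value may vary.

\section{Preliminary Results on Complete Ricci Flows}\label{prelim}

\subsection{Maximum Principle}
For a continuous function $w$, we say that $\square w\le F$ at a point if there is a smooth function $\tilde w\le w$ near that point, equal to $w$ at it, with $\square\tilde w\le F$ there. The inequality $\square w\ge F$ means $\square(-w)\le-F$. The next lemma is Chen's localization argument \cite{Chen}, see also \cite[Proposition 2.2]{HP1}. We include the proof because our functions are not all smooth.

\begin{lemma}\label{mp}
Let $(M,g(t))$, $t\in[a,b]$, be a complete Ricci flow and let $w$ be continuous on $M\times[a,b]$.
\begin{itemize}
\item[(i)] Let $\beta>0$ and $\Theta\ge0$, and suppose that $\square w\le-\beta w^2$ wherever $t>a$ and $w>\Theta$. Then $w\le\max\{\Theta,\frac1{\beta(t-a)}\}$. If moreover $w(\cdot,a)\le\Theta$, then $w\le\Theta$.
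\item[(ii)] Suppose that $w$ is bounded above, that $w(\cdot,a)\le0$, and that $\square w\le Lw$ wherever $t>a$ and $w>0$. Then $w\le0$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $x_0$ and let $d=d_{g(t)}(x_0,\cdot)$. The sublevel sets of $d$ in $M\times[a,b]$ are compact. Indeed, a closed ball at one time is compact, and on it the metrics at nearby times are uniformly close. By \cite[Lemma 8.3]{Per} we have $\square d\ge-C$ on $\{d\ge1\}$. Let $\chi$ be a non-increasing cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\varphi=\chi(d/\ell)^2$ for $\ell>1$. Then $\square\varphi+2|\nabla\varphi|^2/\varphi\le C/\ell$ where $\varphi>0$.

At a positive maximum of $(t-a)\varphi w$ at which $w>\Theta$, we obtain $\beta(t-a)\varphi w\le1+C/\ell$. At a positive maximum of $\varphi w$ at which $t>a$ and $w>\Theta$, we obtain $\beta\varphi w\le C/\ell$. We apply this on each interval $[a,b']\subset[a,b]$ and let $\ell\to\infty$ to get (i).

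For (ii), the function $\hat w=e^{-(L+1)(t-a)}w$ is bounded above, so $\square\hat w\le-\hat w\le-\beta\hat w^2$ on $\{\hat w>0\}$ for some $\beta>0$. Now (i) applies with $\Theta=0$.
\end{proof}

Since $\square R=2|\Ric|^2\ge\frac2nR^2$, every complete flow on $(0,T]$ satisfies $R\ge-\frac n{2t}$.

\subsection{Pseudolocality and Entropy}
We write Perelman's functional \cite{Per} as
\begin{equation*}
\W(g,w,\tau)\coloneqq\int\Big(4\tau|\nabla w|^2+\tau Rw^2-w^2\log w^2-\big(n+\tfrac n2\log4\pi\tau\big)w^2\Big)\,dvol_g.
\end{equation*}
For an open set $U$, $\mu(U,g,\tau)$ is the infimum of $\W(g,w,\tau)$ over non-negative $w\in C_c^\infty(U)$ with $\int w^2=1$. Huang and Peng extended the following results of Perelman \cite{Per} and Wang \cite{Wang} to flows with no curvature bound.

\begin{theorem}[Theorem 1.1 in \cite{HP2}]\label{pseudo}
For every $\alpha\in(0,\frac1{100n})$ there is $\delta=\delta(n,\alpha)>0$ with the following property. Let $(M,g(t))$, $t\in[a,b]$, be a complete Ricci flow and $x\in M$. If
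\begin{equation*}
\mu\big(B_{g(a)}(x,\delta^{-1}\sqrt\tau),g(a),\tau\big)\ge-\delta^2\quad\text{for all }\tau\in(0,b-a],
\end{equation*}
then $|\Rm|(x,t)\le\alpha/(t-a)$ for all $t\in(a,b]$.
\end{theorem}

\begin{theorem}[Sections 2 and 3 in \cite{HP1}]\label{entropy}
Let $(M,g(t))$, $t\in[a,b]$, be a complete Ricci flow with $R\ge-K$, $K\ge0$. Let $\phi\in C_c^\infty(M)$ be non-negative with $\int\phi^2dvol_{g(b)}=1$. Let $\omega$ be the minimal non-negative solution of $-\partial_t\omega=\Delta\omega-R\omega$ with $\omega(b)=\phi^2$. Then:
\begin{itemize}
\item[(i)] $\omega(t)$ is a probability density, $\omega(t)\le e^{K(b-t)}\sup\phi^2$, and $\int|\nabla\sqrt\omega|^2$ is bounded in terms of $K$, $\phi$ and $g(b)$;
\item[(ii)] $\int H\omega\,dvol_{g(t)}$ is non-decreasing for every smooth $H\ge0$ with $\square H\ge0$;
\item[(iii)] for $\tau>0$, the integrals in $\W(g(t),\sqrt{\omega(t)},\tau+b-t)$ converge absolutely, and this quantity is non-decreasing in $t$. In particular, $\mu(M,g(b),\tau)\ge\mu(M,g(a),\tau+b-a)$.
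\end{itemize}
\end{theorem}

\begin{theorem}[Section 4 and Corollary 1.2 in \cite{HP1}]\label{strong}
Let $(N,g_0)$ be complete, with $\Ric\ge-K$ and injectivity radius at least $i_0>0$. Then $\liminf_{\tau\searrow0}\mu(N,g_0,\tau)\ge0$. Moreover, any two complete Ricci flows that are smooth up to $t=0$ and start at $g_0$ agree for a time depending only on $n$, $K$ and $i_0$.
\end{theorem}

\subsection{Estimates Away from the Singular Set}
From now on we work under the assumptions of Theorem \ref{scalar}, with $R_{g_0}\ge-K$ and $K\ge0$. By \eqref{rf}, the flow extends smoothly to $\Omega\times[0,T]$. We set
\begin{equation*}
P_\e\coloneqq\{(x,t)\in\Omega\times[0,T]\ :\ t\le\e\rho(x)^2\}.
\end{equation*}

\begin{lemma}\label{outer}
There is $\e_0\in(0,1)$ such that on $P_{\e_0}$ the metrics $g(t)$ and $g_0$ are uniformly equivalent and, for all $j\ge0$,
\begin{equation*}
|\nabla^j\Rm|\le C_j\rho^{-2-j},\qquad\big|\nabla^j_{g_0}(g(t)-g_0)\big|\le C_j\,t\rho^{-2-j}.
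\end{equation*}
In particular, $|R_{g(t)}-R_{g_0}|$ and $\big||\Rm_{g(t)}|-|\Rm_{g_0}|\big|$ are at most $Ct\rho^{-4}$ there. For each $c>0$ the set $\{\rho\ge c\}$ is closed in $M$.
\end{lemma}
\begin{proof}
Take $\alpha=\frac1{200n}$ in Theorem \ref{pseudo}. If $\e$ is small, depending only on $n$ and the constants in Definition \ref{defadm}, the ball $B_{g_0}(x,2\delta^{-1}\sqrt\e\rho(x))$ is as close to a Euclidean ball as we wish, at its own scale. The same holds for $g(\sigma)$ when $\sigma>0$ is small, depending on $x$. By the Euclidean logarithmic Sobolev inequality, the hypothesis of Theorem \ref{pseudo} then holds at time $\sigma$ for all $\tau\le\e\rho(x)^2$. Letting $\sigma\to0$ gives $|\Rm|\le\alpha/t$ on $P_\e$.

The rest is standard local theory on the ball $B_{g_0}(x,\rho(x)/2\Lambda)$, where $\rho$ is comparable to $\rho(x)$. The shrinking balls lemma \cite[Corollary 3.3]{ST} keeps a smaller evolving ball inside it for a time $c\rho(x)^2$. Chen's local estimate \cite[Theorem 3.1]{Chen} improves the bound $\alpha/t$ to $C\rho(x)^{-2}$. The version of Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT} controls $\nabla^j\Rm$. The other estimates follow by integrating in time.

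Finally, fix a small $t>0$. The estimates show that $\Omega$ contains the $g(t)$-ball in $M$ of a fixed radius about each point of $\{\rho\ge c\}$. So every limit point of this set lies in $\Omega$, and hence in the set.
\end{proof}

Let $\eta\colon\R\to[0,1]$ be smooth, with $\eta=0$ on $(-\infty,2]$ and $\eta=1$ on $[3,\infty)$. For $r>0$ put
\begin{equation*}
\eta_r\coloneqq\eta(\e_0\rho^2/r).
\end{equation*}
By Lemma \ref{outer}, $\eta_r$ is a smooth function on $M$, and $|\nabla\eta_r|^2+|\nabla^2\eta_r|\le C/r$ at all times $t\le r$.

\section{A Modified Scalar Curvature}\label{modified}
Fix $k\in(\sqrt{2n},k_0)$ and $\theta\in(k/k_0,1)$, and set
\begin{equation*}
\kappa\coloneqq\frac kn,\qquad m\coloneqq\frac{k^2}n>2,\qquad u_0\coloneqq\frac\theta4\rho^2.
\end{equation*}
With respect to $g_0$ we have
\begin{equation}\label{u0}
|\nabla u_0|^2\le\theta u_0\ \text{ on }\Omega,\qquad\Delta u_0\ge\frac{\theta k_0}2>\frac k2\ \text{ on }\{0<\rho<\rho_0\}.
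\end{equation}

\subsection{A Family of Supersolutions}
Given a solution $u$ of $\square u=0$ and $\lambda\in\R$, define
\begin{equation*}
Z_\lambda\coloneqq(\kappa t+\lambda)^2R-2(\kappa t+\lambda)\Big(\Delta u-\frac k2\Big)+u-|\nabla u|^2-\frac m2t.
\end{equation*}
We expand this in $\lambda$ as
\begin{equation*}
Z_\lambda=A+2\lambda B+\lambda^2R,\qquad A\coloneqq Z_0,\qquad B\coloneqq\kappa tR-\Delta u+\frac k2.
\end{equation*}
The following identity is a variant of the evolution equation for the weighted scalar curvature, see Streets \cite{Str}. A version for vector fields underlies \cite{HP1}. For $\lambda=0$ it is a forward counterpart of the expander entropy formula of Feldman, Ilmanen and Ni \cite{FIN}.

\begin{lemma}\label{identity}
We have
\begin{equation*}
\square Z_\lambda=2\Big|(\kappa t+\lambda)\Ric-\nabla^2u+\frac\kappa2g\Big|^2\ge\frac2n(B+\lambda R)^2.
\end{equation*}
\end{lemma}
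\begin{proof}
Under the Ricci flow, $\square R=2|\Ric|^2$, $\square\Delta u=2\langle\Ric,\nabla^2u\rangle$ and $\square|\nabla u|^2=-2|\nabla^2u|^2$. Hence
\begin{equation*}
\square Z_\lambda=2\big|(\kappa t+\lambda)\Ric-\nabla^2u\big|^2+2\kappa\big((\kappa t+\lambda)R-\Delta u\big)+\kappa k-\frac m2.
\end{equation*}
Since $\kappa k-\frac m2=\frac{n\kappa^2}2$, this is the stated square. The tensor inside it has trace $B+\lambda R$.
\end{proof}

\subsection{The Heat Flow of the Squared Distance}

\begin{proposition}\label{heat}
There is a solution $u$ of $\square u=0$ on $M\times(0,T]$ such that
\begin{equation*}
0\le u\le1,\qquad|u-u_0|\le Ct,\qquad A\ge0.
\end{equation*}
On $P_{\e_0/4}$ it satisfies $|\nabla(u-u_0)|\le Ct/\rho$ and $|\nabla^2(u-u_0)|\le Ct/\rho^2$.
\end{proposition}
\begin{proof}
Let $\psi_r=\eta_ru_0$. By Lemma \ref{outer} and \eqref{u0}, at all times $t\le r$ we have on $M$
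\begin{equation}\label{psi}
|\psi_r-u_0|\le Cr,\qquad|\Delta\psi_r|\le C,\qquad|\nabla\psi_r|^2\le\psi_r+Cr.
\end{equation}
For small $\sigma>0$, let $u^\sigma$ be the solution of the heat equation on $M\times[\sigma,T]$ with $u^\sigma(\sigma)=\psi_\sigma$, obtained by exhausting $M$ with Dirichlet problems. It takes values in $[0,1]$. For $r\in[\sigma,T]$, Lemma \ref{mp}(ii) and \eqref{psi} give $|u^\sigma-\psi_r|\le Cr$ on $M\times[\sigma,r]$. Taking $t=r$ we get
\begin{equation}\label{close}
|u^\sigma-u_0|\le Ct,
\end{equation}
with $C$ independent of $\sigma$.

Next we bound from below the function $A$ associated with $u=u^\sigma$. At time $\sigma$, \eqref{psi} and $R\ge-\frac n{2\sigma}$ give $A\ge-C\sigma$. To propagate this we need to know that $A$ is bounded below. First, $f=(8+u^2)|\nabla u|^2$ satisfies
\begin{equation*}
\square f=-2|\nabla u|^4-2(8+u^2)|\nabla^2u|^2-8u\,\nabla^2u(\nabla u,\nabla u)\le-|\nabla u|^4\le-\frac{f^2}{81},
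\end{equation*}
so $|\nabla u|$ is bounded by Lemma \ref{mp}(i). Now let $S=\kappa t\Ric-\nabla^2u+\frac\kappa2g$ and $A'=A-|\nabla u|^2$. Then
\begin{equation*}
\square A'=2|S|^2+2|\nabla^2u|^2,\qquad A'=\kappa t\Big(\tr S-\Delta u+\frac k2\Big)+u-2|\nabla u|^2-\frac m2t.
\end{equation*}
Thus $|A'|\le C(1+|S|+|\nabla^2u|)$, so $\square(-A')\le-\beta A'^2$ for some $\beta>0$ wherever $-A'$ is large. By Lemma \ref{mp}(i), $A'$ is bounded below, and therefore so is $A$. Since $\square A\ge0$, Lemma \ref{mp}(ii) yields $A\ge-C\sigma$ on $M\times[\sigma,T]$, with $C$ independent of $\sigma$.

By interior estimates, $u^\sigma$ converges in $C^\infty_{loc}(M\times(0,T])$ along a sequence $\sigma\to0$. The limit $u$ has the first three properties.

On $\Omega$, the function $u-u_0$ vanishes at $t=0$ by \eqref{close} and solves $\square(u-u_0)=\Delta u_0$. Rescale $B_{g_0}(x,\rho(x)/2\Lambda)$ parabolically by $\rho(x)$ and divide $u-u_0$ by $\rho(x)^2$. By Lemma \ref{outer} and \eqref{close}, we obtain a uniformly bounded solution of an equation whose coefficients and right-hand side are uniformly bounded with all derivatives. Schauder estimates up to the initial time bound its derivatives of every order. Integrating the bounds for $\partial_t\nabla$ and $\partial_t\nabla^2$ in time gives the last two estimates.
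\end{proof}

\subsection{Definition and Properties of $G$}
We keep the function $u$ of Proposition \ref{heat}. For $\gamma>0$, to be chosen later, put $A_\gamma=A+\frac\gamma2t>0$ and
\begin{equation*}
Q_s\coloneqq R-2sB+s^2A_\gamma,\qquad G\coloneqq\min_{s\ge0}Q_s=R-\frac{\max\{B,0\}^2}{A_\gamma}.
\end{equation*}
For $s>0$ we have $Q_s=s^2\big(Z_{-1/s}+\frac\gamma2t\big)$.

\begin{proposition}\label{G}
The continuous function $G$ on $M\times(0,T]$ has the following properties.
\begin{itemize}
\item[(i)] $\square G\ge\frac2nG^2$ and $G\ge-\frac n{2t}$.
\item[(ii)] $|\nabla u|^2\le u-\frac{m-\gamma}2t-\kappa^2t^2G$.
\item[(iii)] There are $\e_1>0$ and $K_1\ge0$ such that $G\ge-K_1-Ct\rho^{-4}$ on $P_{\e_1}$.
\end{itemize}
\end{proposition}
\begin{proof}
Fix a point and let $s=\max\{B,0\}/A_\gamma$ be the minimizing parameter there. Then $Q_s\ge G$ everywhere, and $Q_s=G=R-sB$ at the point. By Lemma \ref{identity} if $s>0$, and by the evolution of $R$ if $s=0$,
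\begin{equation*}
\square Q_s\ge\frac2n(R-sB)^2=\frac2nG^2
\end{equation*}
at the point. Applying Lemma \ref{mp}(i) to $-G$ on $[\sigma,T]$ and letting $\sigma\to0$ completes the proof of (i).

For $s=1/(\kappa t)$ we have $\kappa^2t^2Q_s=u-|\nabla u|^2-\frac{m-\gamma}2t$. So (ii) is the inequality $G\le Q_s$.

For (iii) we use Lemma \ref{outer}, Proposition \ref{heat} and \eqref{u0}. Where $\rho<\rho_0$,
\begin{equation*}
B\le-\frac{\theta k_0-k}2+\frac{Ct}{\rho^2}\le0\quad\text{on }P_{\e_1}
\end{equation*}
if $\e_1$ is small. Hence $G=R\ge-K-Ct\rho^{-4}$ there. Where $\rho\ge\rho_0$, the functions $R$ and $B$ are bounded on $P_{\e_1}$, and $A\ge(1-\theta)u_0-Ct\ge c$ if $\e_1$ is small. Hence $G$ is bounded below there.
\end{proof}

\section{Construction of the Supersolution}\label{barrier}

\subsection{The Profile}
For $0<p<q$ and $v\ge0$, consider the confluent hypergeometric function
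\begin{equation*}
h(v)=h_{p,q}(v)\coloneqq\int_0^1e^{-(v-q)z}z^{p-1}(1-z)^{q-p-1}\,dz.
\end{equation*}
It is positive, decreasing and convex, and $h(v)\ge c(1+v)^{-p}$. The $z$-derivative of $e^{-(v-q)z}z^p(1-z)^{q-p}$ equals the integrand multiplied by $p-vz+(v-q)z^2$. Therefore
\begin{equation}\label{ode}
ph+vh'+(v-q)h''=0.
\end{equation}

The next lemma is the place where $m>2$ is used.

\begin{lemma}\label{profile}
There are $p\in(1,2)$, $q\in(p,\frac m2)$ and $0<v_0<v_1$ such that $h=h_{p,q}$ satisfies
\begin{equation}\label{cond}
\frac m2h''\le h\ \text{ on }[v_0,\infty),\qquad v_1-q+\frac m2\,\frac{h(v_1)}{h(v_0)}<0.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathbb E_v$ denote the average with respect to the probability measure on $(0,1)$ proportional to the integrand. Then $-h'/h=\mathbb E_vz$ and $h''/h=\mathbb E_vz^2$. The latter is strictly decreasing in $v$, because its derivative is $\mathbb E_vz\,\mathbb E_vz^2-\mathbb E_vz^3<0$.

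First take $p=1$ and $q=\frac m2$, which is allowed as $m>2$. Evaluating \eqref{ode} at $v=0$ gives $\mathbb E_0z^2=\frac2m$. Hence $\frac m2h''<h$ on $(0,\infty)$, and
\begin{equation*}
-\frac{h'(0)}{h(0)}=\mathbb E_0z>\mathbb E_0z^2=\frac2m.
\end{equation*}
So $h(v_1)/h(0)<1-\frac2mv_1$ for some small $v_1>0$. This remains true with $h(v_0)$ in place of $h(0)$ if $v_0\in(0,v_1)$ is small.

Now the strict inequality $\frac m2h''(v_0)<h(v_0)$ and the second inequality in \eqref{cond} hold for $(p,q)=(1,\frac m2)$. By continuity they persist if we slightly increase $p$ and decrease $q$. The monotonicity of $h''/h$ then gives the first inequality in \eqref{cond}.
\end{proof}

\subsection{The Barrier Argument}

\begin{proof}[Proof of Theorem \ref{super}]
Take $p,q,v_0,v_1,h$ from Lemma \ref{profile}, and define $G$ with $\gamma=\frac m2-q$. Choose $t_0\le\min\{T,1\}$ with $\kappa^2K_1t_0\le\frac\gamma2$. On $M\times(0,t_0]$ set
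\begin{equation*}
v\coloneqq\frac ut,\qquad y\coloneqq-\frac{2t}n(G+K_1).
\end{equation*}
Where $y>0$ we have $G^2\ge(G+K_1)^2$. So Proposition \ref{G}(i) gives
\begin{equation}\label{yeq}
y\le1,\qquad t\,\square y\le y-y^2\quad\text{wherever }y>0.
\end{equation}
Since $-\kappa^2tG=\frac m2y+\kappa^2K_1t$, Proposition \ref{G}(ii) gives
\begin{equation}\label{veq}
t|\nabla v|^2\le v-q+\frac m2y.
\end{equation}
On $P_{\e_1}$ we have $y\le Ct^2\rho^{-4}$ and $1+v\le C\rho^2/t$. Outside $P_{\e_1}$ we have $v\le C$ and $y\le1$. As $p<2$, it follows that everywhere
\begin{equation}\label{tail}
y\le C(1+v)^{-2}\le Ch(v).
\end{equation}
Finally, $t\,\square v=-v$, so \eqref{ode} and \eqref{veq} yield
\begin{equation}\label{heq}
t\,\square\big(h(v)\big)=ph+\big(v-q-t|\nabla v|^2\big)h''\ge ph-\frac m2yh''.
\end{equation}

For $a\ge0$ and $\e>0$ consider the barrier
\begin{equation*}
Y\coloneqq(a+\e t^{1-p})h(v).
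\end{equation*}
At a point where $y>Y$ and $v\ge v_0$, \eqref{heq} and \eqref{cond} give $t\,\square Y\ge Y-yY$. Together with \eqref{yeq}, this shows that at such a point
\begin{equation*}
t\,\square(y-Y)\le(1-y)(y-Y)\le y-Y.
\end{equation*}
By \eqref{tail} and $p>1$, we have $y\le Y$ at all sufficiently small times $\sigma$. We apply Lemma \ref{mp}(ii) on $[\sigma,t_0]$ and let $\e\to0$. This proves the implication
\begin{equation}\label{implication}
\text{if }v\ge v_0\text{ wherever }y>ah(v),\text{ then }y\le ah(v)\text{ on }M\times(0,t_0].
\end{equation}

We use \eqref{implication} twice. First take $a=1/h(v_0)$. Its hypothesis holds because $y\le1$ and $h$ is decreasing. Hence $y\le h(v)/h(v_0)$. At a point with $v=v_1$, \eqref{veq} and \eqref{cond} would now give
\begin{equation*}
0\le t|\nabla v|^2\le v_1-q+\frac m2\,\frac{h(v_1)}{h(v_0)}<0.
\end{equation*}
So $v$ omits the value $v_1$. But $M\times(0,t_0]$ is connected, and $v(x,t)\to\infty$ as $t\searrow0$ for $x\in\Omega$. We conclude that $v>v_1>v_0$ everywhere.

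We may therefore apply \eqref{implication} with $a=0$, and obtain $y\le0$. By \eqref{heq}, the function
\begin{equation*}
H\coloneqq t^{-p}h(u/t)
\end{equation*}
satisfies $\square H\ge0$. Moreover $H\le h(0)t^{-p}$, and $H\ge c(t+u)^{-p}\ge c(t+\rho^2)^{-p}$ by Proposition \ref{heat}.
\end{proof}

Theorem \ref{super} provides a maximum principle starting at time zero.

\begin{corollary}\label{mpzero}
Let $0\le\beta<p-1$ and $t_1\le t_0$. Suppose that $w$ is continuous on $M\times(0,t_1]$, that
\begin{equation*}
w\le\frac{Ct}{(t+\rho^2)^2},
\end{equation*}
and that $\square w\le\frac\beta tw$ wherever $w>0$. Then $w\le0$.
\end{corollary}
\begin{proof}
Since $p<2$, we have $w\le Ct^{p-1}H$. Given $\e>0$, the function $w-\e t^\beta H$ is thus non-positive at all small times $\sigma$. It is bounded above on $M\times[\sigma,t_1]$, and it satisfies the same differential inequality as $w$ wherever it is positive. Apply Lemma \ref{mp}(ii) and let $\e\to0$.
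\end{proof}

\section{Scalar Curvature and Entropy}\label{sent}

\begin{proof}[Proof of Theorem \ref{scalar}]
Let $w=\inf R_{g_0}-R$, so that $\square w\le0$. On $P_{\e_0}$ we have $w\le Ct\rho^{-4}$ by Lemma \ref{outer}. Outside $P_{\e_0}$ we have $w\le C/t$ and $\rho^2\le t/\e_0$. Corollary \ref{mpzero} gives $w\le0$ for $t\le t_0$, and Lemma \ref{mp}(ii) extends this up to time $T$.

By Theorem \ref{entropy}(iii), it suffices to prove the entropy bound at a time $b\le t_0$. Fix $\tau>0$, and let $\phi$ and $\omega$ be as in Theorem \ref{entropy}. As $R\ge-K$, that theorem applies on $[t,b]$ with constants independent of $t>0$. With $\tau_t=\tau+b-t$ we have
\begin{equation}\label{mono}
\W(g(b),\phi,\tau)\ge\W\big(g(t),\sqrt\omega,\tau_t\big).
\end{equation}
Theorem \ref{entropy}(ii) bounds $\int H\omega$ independently of $t$. Hence, for $t\le r\le b$,
\begin{equation}\label{mass}
\int_{\{\eta_r<1\}}\omega\,dvol_{g(t)}\le Cr^p.
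\end{equation}

Put $f_1=\sin(\frac\pi2\eta_r)$ and $f_2=\cos(\frac\pi2\eta_r)$, so that $f_1^2+f_2^2=1$. We have the pointwise inequalities
\begin{align*}
|\nabla\sqrt\omega|^2&\ge|\nabla(f_1\sqrt\omega)|^2-\big(|\nabla f_1|^2+|\nabla f_2|^2\big)\omega,\\
R\omega&\ge Rf_1^2\omega-Kf_2^2\omega,\\
-\omega\log\omega&\ge-f_1^2\omega\log(f_1^2\omega)-Cf_2^2\omega.
\end{align*}
The last one uses $\omega\le C$ and $f_1^2\log f_1^2\ge-f_2^2$. The error terms vanish where $\eta_r=1$, and $|\nabla f_i|^2\le C/r$. So \eqref{mass} gives
\begin{equation}\label{cut}
\W\big(g(t),\sqrt\omega,\tau_t\big)\ge\W\big(g(t),f_1\sqrt\omega,\tau_t\big)-Cr^{p-1}.
\end{equation}

Keep $r$ fixed. By Lemma \ref{outer}, on $\{\rho^2\ge2r/\e_0\}$, which contains the support of $f_1$, the metrics $g(t)$ converge to $g_0$ uniformly with all derivatives. Define $w_t\ge0$ by $w_t^2\,dvol_{g_0}=f_1^2\omega\,dvol_{g(t)}$. Since $\int|\nabla\sqrt\omega|^2$ is bounded,
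\begin{equation*}
\W\big(g(t),f_1\sqrt\omega,\tau_t\big)-\W(g_0,w_t,\tau+b)\longrightarrow0\quad\text{as }t\searrow0.
\end{equation*}
Closed bounded subsets of $\{\rho^2\ge2r/\e_0\}$ are compact, so distance cut-offs approximate $w_t$ by functions of compact support in $\Omega$. Writing $m_t=\int w_t^2\,dvol_{g_0}\in[1-Cr^p,1]$, we obtain
\begin{equation*}
\W(g_0,w_t,\tau+b)\ge m_t\big(\mu(\Omega,g_0,\tau+b)-\log m_t\big).
\end{equation*}
Combine this with \eqref{mono} and \eqref{cut}, let $t\to0$ and then $r\to0$. We get $\W(g(b),\phi,\tau)\ge\mu(\Omega,g_0,\tau+b)$, and $\phi$ was arbitrary.
\end{proof}

\begin{remark}
Theorem \ref{scalar} gives topological obstructions to flowing out of singular spaces. For example, no Ricci flow on the K3 manifold has the regular part of the flat orbifold $T^4/\{\pm1\}$ as initial condition. Such a flow would have $R\ge0$. As K3 admits no metric with $R>0$, the flow would be static and Ricci-flat, by the strong maximum principle. It would then be flat on an open set, hence flat by analyticity, which is impossible.
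\end{remark}

\section{Proof of the Main Theorem}\label{smain}

\begin{proof}[Proof of Theorem \ref{main}]
The manifold $\Omega=N\setminus\Sigma$ is $k_0$-admissible for some $k_0>\sqrt{2n}$ and has bounded scalar curvature, so the previous sections apply. Let $c_n$ be a constant such that $\square|\Rm|\le c_n|\Rm|^2$ wherever $\Rm\ne0$. Fix $\alpha\in(0,\frac1{100n})$ with $2c_n\alpha<p-1$, and let $\delta$ be given by Theorem \ref{pseudo}.

By Theorems \ref{scalar} and \ref{strong}, there is $t_1\in(0,\min\{t_0,\e_0^4\}]$ such that
\begin{equation*}
\mu(M,g(\sigma),\tau)\ge\mu(\Omega,g_0,\sigma+\tau)\ge\mu(N,g_0,\sigma+\tau)\ge-\delta^2
\end{equation*}
whenever $\sigma+\tau\le t_1$. We apply Theorem \ref{pseudo} on $[\sigma,t_1]$ at every point of $M$ and let $\sigma\to0$. This gives
\begin{equation}\label{alpha}
|\Rm|\le\frac\alpha t\quad\text{on }M\times(0,t_1].
\end{equation}

We claim that the curvature is bounded up to time zero. Let $K_0>\sup_N|\Rm_{g_0}|$ and $\xi(t)=K_0/(1-c_nK_0t)$, and decrease $t_1$ so that $\xi\le2K_0$ on $[0,t_1]$. Wherever $w=|\Rm|-\xi$ is positive, \eqref{alpha} gives
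\begin{equation*}
\square w\le c_n\big(|\Rm|+\xi\big)w\le\frac{2c_n\alpha}tw.
\end{equation*}
On $P_{\e_0}$ we have $w\le Ct\rho^{-4}$ by Lemma \ref{outer}, and outside it $w\le\alpha/t$. Corollary \ref{mpzero} yields $|\Rm|\le2K_0$ on $M\times(0,t_1]$.

\medskip
Next we show by induction that every $\nabla^j\Rm$ is bounded on $M\times(0,t_1]$. Let $j\ge1$ and suppose that this is known for lower orders. Then
\begin{equation*}
\square|\nabla^j\Rm|\le C_1\big(|\nabla^j\Rm|+1\big)\quad\text{wherever }\nabla^j\Rm\ne0.
\end{equation*}
Shi's argument, applied on $[\sigma,t_1]$ to $(t-\sigma)|\nabla^j\Rm|^2+C|\nabla^{j-1}\Rm|^2$, gives $|\nabla^j\Rm|\le Ct^{-1/2}$. In particular,
\begin{equation*}
|\nabla^j\Rm|\le\frac{Ct}{(t+\rho^2)^2}\quad\text{on }\{\rho^2\le t^{3/4}\}.
\end{equation*}

The region $\{\rho^2\ge t^{3/4}\}$ lies in $P_{\e_0}$, because $t_1\le\e_0^4$. Each time derivative of $f=|\nabla^j\Rm|^2$ is a universal contraction of covariant derivatives of the curvature. So it is bounded on $\Omega$ at $t=0$, since $g_0$ has bounded geometry, and $|\partial_t^\ell f|\le C\rho^{-4-2j-2\ell}$ on $P_{\e_0}$. Taylor's formula with $\ell=3(2+j)$ gives
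\begin{equation*}
f\le C+Ct^\ell\rho^{-4-2j-2\ell}\le C\quad\text{on }\{\rho^2\ge t^{3/4}\}.
\end{equation*}
Consequently, for large $C_2$, the function $w=e^{-C_1t}(|\nabla^j\Rm|+1)-C_2$ satisfies the assumptions of Corollary \ref{mpzero} with $\beta=0$. Hence $w\le0$, which completes the induction.

It follows that $g(t)$ extends smoothly to $M\times[0,t_1]$. The metric $g(0)$ is uniformly equivalent to $g(t_1)$, hence complete, and it equals $g_0$ on $\Omega$.

\medskip
It remains to identify $M$ with $N$. Denote the isometric embedding by $\iota\colon(\Omega,g_0)\to(M,g(0))$. Each point of $\Sigma$ lies in a normal ball $U\subset N$ centred at some $x\in\Omega$. The smooth map
\begin{equation*}
\exp_{\iota(x)}\circ\,d\iota_x\circ\exp_x^{-1}\colon U\to M
\end{equation*}
agrees with $\iota$ at every point whose radial segment from $x$ avoids $\Sigma$. Such points are dense in $U$, because $\Sigma$ has codimension at least two. So $\iota$ extends smoothly to $N$, and by continuity the extension is a local isometry. As $N$ is complete, it is a covering map. It is injective on the dense open set $\Omega$, so it has one sheet and is an isometry.

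Thus $g(t)$ is a complete Ricci flow on $N$, smooth up to $t=0$, with $g(0)=g_0$. On compact time intervals the Hamilton--Shi flow has bounded curvature and injectivity radius bounded below. Repeated application of Theorem \ref{strong} shows that the two flows agree as long as both are defined.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For an instantaneously complete flow, the embedding $N\setminus\Sigma\to M$ is already surjective. It cannot extend to a bijection $N\to M$ unless $\Sigma=\emptyset$. The second statement is the case $N=\R^n$, $\Sigma=\{0\}$ of Theorem \ref{main}, since $n>\sqrt{2n}$ for $n\ge3$.
\end{proof}

\end{document}
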